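\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=25mm, right=25mm, bottom=30mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{question}[theorem]{Question}
\newcommand{\N}{\mathbb N}
\newcommand{\FU}{\operatorname{FU}}
\newcommand{\FS}{\operatorname{FS}}
\begin{document}
\title{\Large\textbf{P-POINTS FROM COUNTABLE EXTREMALLY DISCONNECTED GROUPS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A topological group is called `extremally disconnected' if disjoint open sets have disjoint closures. Zelenyuk proved that if such a group contains a countable discrete set that is not closed then there is a P-point. Reznichenko and Sipacheva proved that if there is any countable non-discrete extremally disconnected group then there is a rapid ultrafilter, leaving open whether there must be a P-point. We show that there must.

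We also show that every union ultrafilter is stable, which answers a question going back to Blass in 1987. Both results come from one 2-colouring of a countable Boolean group, obtained by counting the jumps of a walk through first occurrences.
\end{abstract}

\section{Introduction}
Let $G$ be a topological group (always assumed Hausdorff). We say that $G$ is \textit{extremally disconnected} if the closure of each open set is open, or equivalently if disjoint open sets have disjoint closures. This is a Ramsey property: whenever the non-identity elements are 2-coloured with both colour classes open, some punctured neighbourhood of the identity is monochromatic. Discrete groups have this property trivially, and in 1967 Arhangel'skii \cite{Arh} asked whether there are others. What does it take to build a countable one?

A sufficiently good ultrafilter on $\N=\{0,1,2,\ldots\}$ is enough. Sirota \cite{Sir} gave an example under the continuum hypothesis, and Louveau \cite{Lou} showed that a selective ultrafilter suffices. Malykhin \cite{Mal} used Martin's axiom to build a countable \textit{maximal} group, meaning one in which exactly one non-principal ultrafilter converges to the identity, and such groups are extremally disconnected too.

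All of these assumptions produce P-points. Recall that a non-principal ultrafilter $p$ on $\N$ is a \textit{P-point} if for any $S_1,S_2,\ldots\in p$ there is a $T\in p$ with $T\setminus S_n$ finite for every $n$. Shelah (see \cite{Wim}) showed that the existence of P-points cannot be proved in ZFC. Our main result is that they cannot be avoided here.

\begin{theorem}\label{thm:ed}
If there is a countable non-discrete extremally disconnected topological group, then there is a P-point.
\end{theorem}

This was known under additional hypotheses on the group. Protasov \cite{Pro} proved it for maximal groups, and Zelenyuk \cite{Zel} for groups containing a countable discrete set that is not closed. The strongest result we know of that needs no additional hypothesis is due to Reznichenko and Sipacheva \cite{RS}, who obtained a \textit{rapid} ultrafilter, that is, one in which the increasing enumerations of the members form a dominating family. The question of whether one also obtains a P-point was left open there. The two conclusions are quite different. For example, the Silver model has rapid ultrafilters, so that their theorem says nothing about it, but Chodounsk\'y and Guzm\'an \cite{CG} showed that it has no P-points. By Theorem \ref{thm:ed}, every countable extremally disconnected group in that model is discrete.

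Our method also settles a problem about Hindman's theorem \cite{Hin}. By a \textit{disjoint family} we mean an infinite family $X$ of pairwise disjoint non-empty finite subsets of $\N$, and we write $\FU(X)$ for the set of non-empty finite unions of its members. An ultrafilter $\mathcal U$ on the non-empty finite subsets of $\N$ is a \textit{union ultrafilter} if it has a base of sets of the form $\FU(X)$. It is an \textit{ordered-union ultrafilter} if these $X$ can be taken to have the form $\{s_1,s_2,\ldots\}$ with $\max s_i<\min s_{i+1}$ for all $i$. Finally, $\mathcal U$ is \textit{stable} if, whenever $\FU(X_1),\FU(X_2),\ldots\in\mathcal U$, there is a disjoint family $Z$ with $\FU(Z)\in\mathcal U$ such that each $\FU(X_n)$ contains all but finitely many members of $Z$.

Stability was introduced by Blass \cite{Bla}, and the question of whether every ordered-union ultrafilter is stable dates from that paper. Blass and Hindman \cite{BH} showed that union ultrafilters give rise to P-points, and Krautzberger \cite{Kra} found several conditions equivalent to the stability of a union ultrafilter. We show that stability is automatic, even without the ordering.

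\begin{theorem}\label{thm:union}
Every union ultrafilter is stable.
\end{theorem}

Blass \cite{Bla} showed that an ordered-union ultrafilter is stable if and only if, for every finite colouring of the pairs $(s,t)$ with $\max s<\min t$, it has a member in which all such pairs have one colour. So an ultrafilter that supplies the monochromatic sets for Hindman's theorem also supplies them for the Milliken--Taylor theorem for pairs. As another consequence, the model of Raghavan and Stepr\=ans \cite{RaS}, which has non-isomorphic selective ultrafilters but no stable ordered-union ultrafilter, has no ordered-union ultrafilter at all.

Both theorems reduce to a statement about colourings. A group $G$ is \textit{Boolean} if $x+x=0$ for all $x\in G$. A \textit{scale} on $G$ is a sequence of sets $G=U_0\supseteq U_1\supseteq\cdots$, with intersection $\{0\}$, such that $U_{n+1}+U_{n+1}\subseteq U_n$ for all $n$. Given a scale, we call a set \textit{bounded} if for every $n$ it is covered by finitely many translates of $U_n$. We call a colouring of $G\setminus\{0\}$ \textit{local} if for every $x\neq0$ there is a finite collection of sets of the form $g+U_n$ such that each $y\neq 0$ lying in exactly the same ones as $x$ has the same colour as $x$. We write $6V$ for the sumset $V+V+V+V+V+V$.

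\begin{theorem}\label{thm:col}
Let $G$ be a countable Boolean group with a scale $(U_n)_{n\geq0}$. Then there is a local 2-colouring $\theta$ of $G\setminus\{0\}$ such that, whenever $0\in V\subseteq G$ and $6V\setminus\{0\}$ is monochromatic, the set $V\cap U_N$ is bounded for some $N$.
\end{theorem}

To see where the difficulty lies, suppose that the $U_n$ are subgroups, each of infinite index in the one before. For any fixed $n$, Hindman's theorem gives a subgroup of $U_n$ with infinite image in $U_n/U_{n+1}$ whose non-zero elements all have one colour. No colouring can prevent this. What $\theta$ has to prevent is a single subgroup having infinite image in infinitely many of these quotients, and so it has to make different values of $n$ interact.

The idea of counting jumps comes from the characterisation of eventually periodic words by Ivan, Leader and Zamboni \cite{ILZ}. They describe a finite word by the position of its first occurrence, and show that for the relevant concatenations the end of that occurrence depends only on the last factor. They then colour by the parity of a number of `jumps', and compare two sums that differ in one summand. Our set-up has some resemblance to theirs: we shall record, for each $n$, the first occurrence of $x$ up to an error in $U_n$. The late occurrences for a sum again depend only on its last term, and we shall find two sums $b+c$ and $a+b+c$ whose numbers of jumps differ by exactly one. The main step is to use each position as the accuracy with which we continue, or rather to run this process backwards, so that the jumps form a descending walk.

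Colourings by the parity of a number of gaps have a long history in this area: see for example \cite{BH}, \cite{BHS} and \cite{Kra}. Counting the steps of a walk is familiar from the work of Todorcevic \cite{Tod}. We were led to look for such a colouring by Zelenyuk's theorem \cite{Zel2} that $\beta\mathbb Z$ has no infinite strictly increasing chain of principal left ideals. None of these results is needed in the proofs.

In Section 2 we deduce Theorems \ref{thm:ed} and \ref{thm:union} from Theorem \ref{thm:col}, and in Section 3 we construct the colouring. Section 4 contains some questions that remain open, including Arhangel'skii's problem for uncountable groups.

\section{The link between the three theorems}
We start with topological groups. The only outside result that we need is Malykhin's theorem \cite{Mal} that every extremally disconnected topological group has an open Boolean subgroup.

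\begin{theorem}
Theorem \ref{thm:col} implies Theorem \ref{thm:ed}.
\end{theorem}
\begin{proof}
Let $G$ be countable, non-discrete and extremally disconnected. An open subgroup inherits all three properties, so we may assume that $G$ is Boolean. Since $G$ is regular and closures of open sets are open, $0$ has a base of clopen neighbourhoods. Throughout this proof, `neighbourhood' means neighbourhood of $0$. We enumerate $G\setminus\{0\}$ as $x_1,x_2,\ldots$.

\begin{claim}\label{cl:bounded}
For any neighbourhoods $K_1,K_2,\ldots$ there is a neighbourhood that, for every $n$, is covered by finitely many translates of $K_n$.
\end{claim}
\begin{proof}
Let $U_0=G$, and for $n\geq1$ choose inductively a clopen neighbourhood $U_n\subseteq K_n$ with $U_n+U_n\subseteq U_{n-1}$ and $x_n\notin U_n$. This is a scale. Let $\theta$ be the colouring given by Theorem \ref{thm:col}. As $\theta$ is local and every set $g+U_n$ is clopen, the two colour classes are open. Their closures are therefore disjoint, so some neighbourhood misses one of the classes. By continuity of addition, there is a neighbourhood $V$ with $6V\setminus\{0\}$ monochromatic. For some $N$ the neighbourhood $V\cap U_N$ is bounded, and so has the required property.
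\end{proof}

For any scale and any $x\neq0$, the \textit{level} $\ell(x)$ of $x$ is the greatest $n$ such that $x\in U_n$.

\begin{claim}\label{cl:level}
There is a scale of clopen neighbourhoods with the following property: for every $x\neq0$ there is an $m$ such that, for all $y\in U_m$, the sum $x+y$ is non-zero and has level $\ell(x)$.
\end{claim}
\begin{proof}
Again we choose the $U_n$ inductively, with $U_n+U_n\subseteq U_{n-1}$ and $x_n\notin U_n$. When we come to $U_{n+1}$, where $n\geq1$, there is already a $j<n$ such that $x_n$ lies in the open set $U_j\setminus U_{j+1}$. We take $U_{n+1}$ small enough that $x_n+U_{n+1}\subseteq U_j\setminus U_{j+1}$.
\end{proof}

From now on levels refer to the scale of Claim \ref{cl:level}. Define
$$p=\{S\subseteq\N:\ \ell(O\setminus\{0\})\subseteq S\text{ for some neighbourhood }O\}.$$
This is a proper filter, because $G$ is not discrete. It contains the cofinite sets, because each $U_n$ is a neighbourhood. For any $S\subseteq\N$, the sets $\ell^{-1}(S)$ and $\ell^{-1}(\N\setminus S)$ are open and disjoint, so some neighbourhood misses one of them. Thus $p$ is a non-principal ultrafilter.

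To see that $p$ is a P-point, let $S_1,S_2,\ldots\in p$. For each $n$, choose a neighbourhood $K_n$ such that every non-zero element of $K_n+K_n$ has its level in $S_n$. Let $O$ be the neighbourhood given by Claim \ref{cl:bounded}, and let $T=\ell(O\setminus\{0\})$, so that $T\in p$.

Suppose that $T\setminus S_n$ is infinite for some $n$, and choose one element of $O$ at each level in $T\setminus S_n$. Infinitely many of these elements lie in a single translate $g+K_n$. Let $x$ be one of them. By Claim \ref{cl:level}, if $y$ is another one of large enough level then $x+y\neq0$ and $\ell(x+y)=\ell(x)\notin S_n$. But $g+g=0$, so $x+y\in K_n+K_n$. This contradicts the choice of $K_n$.
\end{proof}

We remark that the same conclusion holds for an extremally disconnected group of any size, provided that it has a countable subset that is not closed. Such a group has a countable non-discrete subgroup $H$. Two disjoint relatively open subsets of $H$ are countable, and each misses the closure of the other, so by regularity they lie in disjoint open subsets of the whole group. Hence they have disjoint closures, and Theorem \ref{thm:ed} applies to $H$.

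\begin{theorem}
Theorem \ref{thm:col} implies Theorem \ref{thm:union}.
\end{theorem}
\begin{proof}
Let $G$ be the group of all finite subsets of $\N$ under symmetric difference. For a disjoint family $X$, the set $\langle X\rangle=\FU(X)\cup\{\emptyset\}$ is a subgroup of $G$.

Let $\mathcal U$ be a union ultrafilter. For each $i$, the set $\{s:i\in s\}$ contains no two disjoint sets, and so is not in $\mathcal U$. Hence $\{s:\min s\geq n\}\in\mathcal U$ for every $n$. Now suppose that $\FU(X_1),\FU(X_2),\ldots\in\mathcal U$. Replacing these sets by smaller ones only strengthens what we have to prove, so we may assume that they decrease and that every member of $X_n$ has minimum at least $n$. Then $U_0=G$ and $U_n=\langle X_n\rangle$ form a scale.

Let $\theta$ be given by Theorem \ref{thm:col}. One of its colour classes belongs to $\mathcal U$, so there is a monochromatic set $\FU(Y)\in\mathcal U$. The subgroup $V=\langle Y\rangle$ satisfies $6V=V$, and so $V\cap U_N$ is bounded for some $N$. Choose a disjoint family $Z$ such that $\FU(Z)\in\mathcal U$ and $\FU(Z)\subseteq V\cap U_N$.

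Suppose that, for some $n\geq 1$, infinitely many members of $Z$ lie outside $U_n$. Since $Z$ is bounded, infinitely many of these lie in one coset of $U_n$. Let $z$ be one of them. The members of $X_n$ that meet $z$ have finite union, so we may choose another member $z'$ of $Z$, in the same coset, that is disjoint from this union. Now $z\cup z'=z+z'\in U_n$ is a union of members of $X_n$, none of which meets both $z$ and $z'$. It follows that $z\in U_n$, a contradiction.
\end{proof}

There is a corresponding statement for sums. Write $\FS(y_i)$ for the set of non-empty finite sums of terms, with distinct indices, of an infinite sequence $(y_i)$. A non-principal ultrafilter $p$ on an abelian group is \textit{strongly summable} if it has a base of such sets. Then for any $A_1,A_2,\ldots\in p$ there is a sequence $(y_i)$, with $\FS(y_i)\in p$, such that each $A_n$ contains all the finite sums from some tail of the sequence.

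Indeed, if $\{x:x+x=0\}\notin p$ then, by a theorem of Fern\'andez-Bret\'on \cite{FB}, $p$ is the image of a union ultrafilter under a map of the form $s\mapsto\sum_{i\in s}x_i$, and the statement follows from Theorem \ref{thm:union}. Otherwise $p$ concentrates on a countable Boolean group and has a base of punctured subgroups. Choose a scale of subgroups $U_n\in p$ with $U_n\setminus\{0\}\subseteq A_n$ for $n\geq1$. As above, Theorem \ref{thm:col} gives a bounded subgroup $H\in p$. Enumerate $H$, and build a basis $y_1,y_2,\ldots$ of it as follows: take the first element outside the span $E$ of the vectors chosen so far, and let $y_i$ have the greatest level in its coset modulo $E$. For non-zero $e\in E$ we have $\ell(y_i+e)\leq\ell(y_i)$, which forces $\ell(y_i+e)=\min(\ell(y_i),\ell(e))$. Hence the $y_i$ of level less than $n$ are independent modulo $U_n$. As $H$ is bounded there are only finitely many of them, as required.

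\section{Constructing the colouring $\theta$}
In this section we prove Theorem \ref{thm:col}. Fix a countable Boolean group $G$ and a scale $(U_n)_{n\geq0}$, and fix finite subgroups $\{0\}=G_0\subseteq G_1\subseteq\cdots$ whose union is $G$. As before, $\ell(x)$ denotes the level of $x$.

For $x\neq0$, the \textit{first occurrence of $x$ to accuracy $n$} is
$$A_x(n)=\min\{k:x\in G_k+U_n\}.$$
It will be more convenient to work with the inverse function
$$\lambda_x(k)=\sup\{n:A_x(n)\leq k\}=\sup\{n:x\in G_k+U_n\},$$
which is the best accuracy to which $x$ has occurred by position $k$. Note that $\lambda_x$ is non-decreasing, that $\lambda_x(0)=\ell(x)$, and that $\lambda_x(k)=\infty$ as soon as $x\in G_k$.

\begin{proof}[Proof of Theorem \ref{thm:col}]
The proof has three stages. In Stage 1 we define the colouring, by iterating $\lambda_x$ from a suitable starting point. In Stage 2 we show that if the conclusion fails for $V$ then, at each of infinitely many levels, $V+V$ has elements whose first occurrences at the next levels are arbitrarily late. In Stage 3 we add up three such elements and count the jumps.

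\medskip
\textit{Stage 1.} We say that $k$ is a \textit{cut} for $x$ if $k\geq\ell(x)+4$ and $\lambda_x(k)\geq k$. Every large enough $k$ is a cut, and we write $m(x)$ for the least one.

The \textit{walk} of $x$ is the sequence $k_0,k_1,\ldots$ defined as follows. It starts at $k_0=m(x)-1$. If $k_i\leq\ell(x)+3$ then it stops, and otherwise it \textit{jumps} to $k_{i+1}=\lambda_x(k_i)$. In the latter case we have inductively $\ell(x)+4\leq k_i<m(x)$, so $k_i$ is not a cut, and thus
$$\ell(x)\leq k_{i+1}<k_i.$$
So the walk is strictly decreasing, never goes below $\ell(x)$, and stops. Let $J(x)$ be the number of jumps it makes, and define
$$\theta(x)=J(x)\bmod 2.$$

For example, let $G$ consist of the finite sets of positive integers, and let $G_k$ consist of the subsets of $\{1,\ldots,k\}$. Give each positive integer a label in $\N$, and let $U_n$ consist of the sets all of whose labels are at least $n$. Then $\lambda_x(k)$ is the least label of an element of $x$ greater than $k$. If $20$, $50$ and $60$ have labels $1$, $10$ and $30$ respectively, we obtain the following walks.
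\begin{center}
\begin{tabular}{|c|c|c|l|c|}
\hline
$x$&$\ell(x)$&$m(x)$&walk of $x$&$J(x)$\\
\hline
$\{60\}$&30&60&$59,\ 30$&1\\
$\{50,60\}$&10&60&$59,\ 30,\ 10$&2\\
$\{20,50,60\}$&1&60&$59,\ 30,\ 10,\ 1$&3\\
\hline
\end{tabular}
\end{center}
The last two rows show the behaviour that we shall reproduce in Stage 3.

\begin{claim}
The colouring $\theta$ is local.
\end{claim}
\begin{proof}
Let $m=m(x)$, and suppose that $y\neq0$ lies in the same sets $g+U_n$ as $x$ does, for $g\in G_m$ and $n\leq m$. Then $\min(\lambda_y(k),m)=\min(\lambda_x(k),m)$ for every $k\leq m$. Since $\ell(x)<m$, taking $k=0$ gives $\ell(y)=\ell(x)$. It follows that $x$ and $y$ have the same cuts up to $m$, so $m(y)=m$. Every point of the walk of $x$ is less than $m$, and hence the two walks are identical.
\end{proof}

\textit{Stage 2.} We need two facts about addition. The first is that a summand which has already occurred has no effect. Since $G_k$ is a subgroup, for non-zero $x$ and $x+g$ we have
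\begin{equation}\label{eq:early}
\lambda_{x+g}(k)=\lambda_x(k)\qquad\text{whenever }g\in G_k.
\end{equation}
The second concerns summands of high level. For $n\geq1$ and $r\geq0$, we say that $x$ is \textit{$(n,r)$-remote} if $x\in U_n$ and $x\notin G_r+U_{n+2}$. In other words, $A_x(n)=0$ but $A_x(n+2)>r$.

\begin{claim}\label{cl:remote}
If $x$ is $(n,r)$-remote and $z\in U_{n+3}$, then $x+z\neq0$ and
$$n-1\leq\lambda_{x+z}(k)\leq n+2\qquad\text{for all }k\leq r.$$
\end{claim}
\begin{proof}
The lower bound holds because $x+z\in U_n+U_n\subseteq U_{n-1}$. If $x+z$ were in $G_r+U_{n+3}$, then $x$ would be in $G_r+U_{n+3}+U_{n+3}\subseteq G_r+U_{n+2}$, which it is not. This gives the other two assertions.
\end{proof}

Now suppose, for a contradiction, that $0\in V$, that $6V\setminus\{0\}$ is monochromatic, and that no set $V\cap U_N$ is bounded. Let $W=V+V$. We call $n\geq 1$ \textit{persistent} if $W$ contains an $(n,r)$-remote element for every $r$.

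\begin{claim}\label{cl:persistent}
There are infinitely many persistent numbers.
\end{claim}
\begin{proof}
Fix $N\geq2$, and let $V'=V\cap U_N$. Consider those $j$ for which $V'\subseteq G_s+U_j$ for some $s$. They form an initial segment of $\N$, which contains $N$ and, as $V'$ is not bounded, is finite. Let $j\geq N$ be the greatest of them, and choose a corresponding $s$.

The finitely many sets $V'\cap(g+U_j)$, for $g\in G_s$, cover $V'$. By the maximality of $j$, one of them, say $C$, is not contained in $G_r+U_{j+1}$ for any $r$. Fix $v'\in C$. For any $r$ large enough that $v'\in G_r$, choose $v\in C$ outside $G_r+U_{j+1}$. Then $v+v'\in W$ also lies outside $G_r+U_{j+1}$, while $v+v'\in U_j+U_j\subseteq U_{j-1}$. So $v+v'$ is $(j-1,r)$-remote, and hence also $(j-1,r')$-remote for all $r'\leq r$. Thus $j-1\geq N-1$ is persistent.
\end{proof}

\textit{Stage 3.} Using Claim \ref{cl:persistent}, we make the following choices, in the order given.
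\begin{enumerate}
\item Choose persistent numbers $n_1$ and $n_2\geq n_1+7$, and an $(n_1,n_2+2)$-remote element $a\in W$.
\item Choose a persistent number $n_3\geq n_2+7$ with $a\in G_{n_3-1}$, and let $r_0=n_3+5$.
\item Choose an $(n_2,r_0)$-remote element $b_0\in W$, and then $r_1>r_0$ with $b_0\in G_{r_1}$.
\item Choose an $(n_2,r_1)$-remote element $b_1\in W$, and then $r_2>r_1$ with $b_1\in G_{r_2}$.
\item Choose an $(n_3,r_2)$-remote element $c\in W$.
\end{enumerate}
By Claim \ref{cl:remote} with $z=0$, we have
\begin{equation}\label{eq:c}
n_3-1\leq\lambda_c(k)\leq n_3+2\qquad\text{for all }k\leq r_2.
\end{equation}
We know nothing about how the walk of $c$ behaves above $r_2$, or about where it first lands at or below $r_2$. This is why we have prepared two elements $b_0$ and $b_1$.

\begin{claim}\label{cl:miss}
The walk of $c$ misses at least one of the intervals $(r_0,r_1]$ and $(r_1,r_2]$.
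\end{claim}
\begin{proof}
Once the walk is at a point that is at most $r_2$, every later point is at most $n_3+2$, by \eqref{eq:c}. So it has at most one point in $(r_0,r_2]$.
\end{proof}

Choose $i\in\{0,1\}$ such that the walk of $c$ misses $(r_i,r_{i+1}]$, and write $b=b_i$, $r=r_i$ and $R=r_{i+1}$. Thus $b$ is $(n_2,r)$-remote, and $a,b\in G_R$. We shall compare
$$x=b+c\qquad\text{and}\qquad y=a+b+c.$$
Since $c\in U_{n_3}\subseteq U_{n_2+3}$, Claim \ref{cl:remote} shows that $x\neq0$ and
\begin{equation}\label{eq:x}
n_2-1\leq\lambda_x(k)\leq n_2+2\qquad\text{for all }k\leq r.
\end{equation}
In particular $x\in U_{n_2-1}\subseteq U_{n_1+3}$. So Claim \ref{cl:remote}, applied to $a$, shows that $y\neq0$ and
\begin{equation}\label{eq:y}
n_1-1\leq\lambda_y(k)\leq n_1+2\qquad\text{for all }k\leq n_2+2.
\end{equation}
Taking $k=0$ in \eqref{eq:c}, \eqref{eq:x} and \eqref{eq:y} gives bounds on the levels of $c$, $x$ and $y$, which we shall use freely. Finally, \eqref{eq:early} tells us that
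\begin{equation}\label{eq:agree}
\lambda_y(k)=\lambda_x(k)\ \text{ for }k\geq n_3-1,\qquad\text{and}\qquad\lambda_y(k)=\lambda_x(k)=\lambda_c(k)\ \text{ for }k\geq R.
\end{equation}

\begin{claim}\label{cl:start}
The walks of $c$, $x$ and $y$ start at the same point.
\end{claim}
\begin{proof}
All three levels are at most $n_3+2$, and $r_2\geq n_3+7$. So by \eqref{eq:agree} the three elements have the same cuts above $r_2$. It remains to check that none of them has a cut $k\leq r_2$.

A cut for $c$ is at least $\ell(c)+4\geq n_3+3$, so by \eqref{eq:c} there is none with $k\leq r_2$. In the same way, \eqref{eq:x} shows that $x$ has no cut $k\leq r$, and \eqref{eq:y} shows that $y$ has no cut $k\leq n_2+2$. If $n_2+2<k\leq r$ then
$$\lambda_y(k)\leq\lambda_y(r)=\lambda_x(r)\leq n_2+2<k,$$
so $k$ is not a cut for $y$. Lastly, if $r<k\leq r_2$ and $w$ is either $x$ or $y$, then
$$\lambda_w(k)\leq\lambda_w(r_2)=\lambda_c(r_2)\leq n_3+2<k,$$
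so $k$ is not a cut for $w$.
\end{proof}

\begin{claim}\label{cl:jump}
We have $J(y)=J(x)+1$.
\end{claim}
\begin{proof}
The walk of $c$ ends at a point that is at most $\ell(c)+3\leq r_0\leq r$. Let $t$ be its first point that is at most $r$. Then $t\geq\ell(c)\geq n_3-1$, and by the choice of $i$ all earlier points are greater than $R$. Neither the walk of $x$ nor the walk of $y$ can stop at a point greater than $R$. So, by Claim \ref{cl:start} and \eqref{eq:agree}, both of them follow the walk of $c$ as far as $t$.

Since $t\geq n_2+6$, while $\ell(x)$ and $\ell(y)$ are at most $n_2+2$, neither walk stops at $t$. By \eqref{eq:agree} they jump to the same point $q=\lambda_x(t)=\lambda_y(t)$, and by \eqref{eq:x} we have
$$n_2-1\leq q\leq n_2+2.$$
As $q\leq n_2+2\leq\ell(x)+3$, the walk of $x$ stops at $q$. On the other hand $q\geq n_1+6>\ell(y)+3$, so the walk of $y$ jumps again, to $\lambda_y(q)$. By \eqref{eq:y} we have $\lambda_y(q)\leq n_1+2\leq\ell(y)+3$, and so it stops there.
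\end{proof}

By Claim \ref{cl:jump}, $x$ and $y$ have different colours. But $a,b,c\in V+V$ and $0\in V$, so both belong to $6V\setminus\{0\}$. This contradiction finishes the proof of Theorem \ref{thm:col}.
\end{proof}

\section{Open Problems}
We used countability to write $G$ as an increasing union of finite subgroups. This ensures that every element has a cut, so that its walk has somewhere to start. In an uncountable group an element need not be well approximated by any of a given sequence of finite subgroups, and we do not know what should replace the walk. So our results do not settle Arhangel'skii's original problem, of whether ZFC proves that some non-discrete extremally disconnected group exists. The following seems to be the natural extension of Theorem \ref{thm:ed}.

\begin{question}
Suppose that there is a non-discrete extremally disconnected group in which the identity is a countable intersection of open sets. Must there be a P-point?
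\end{question}

Returning to countable groups, Theorem \ref{thm:ed} and the theorem of Reznichenko and Sipacheva give a P-point and a rapid ultrafilter, but the two are constructed in different ways. In Sirota's example the ultrafilter $p$ of Section 2 is selective, and so has both properties. In general we see no reason why $p$ should be rapid.

\begin{question}
If there is a countable non-discrete extremally disconnected group, must there be a single ultrafilter that is both rapid and a P-point?
\end{question}

\end{document}
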